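# Postcritically finite rational maps over abelian, totally real and CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the maximal abelian extension of a number field, or the field of totally real numbers. We prove that, apart from flexible Lattès maps, only finitely many postcritically finite points of the moduli space of degree $d$ rational maps have bounded degree over $F$. The critical height of the remaining points of bounded degree is bounded away from zero. This proves three conjectures of G.-R. Zhang, and gives finiteness over the union of all CM fields.

## 1. Introduction

Fix $d\ge2$. Let $\mathsf M_d$ be the moduli space of rational maps of degree $d$, an affine variety over $\mathbb Q$. Let $\mathsf L_d$ be the flexible Lattès locus, which is empty or a closed curve. The *critical height* of $f\in\overline{\mathbb Q}(z)$ is $h_{\rm crit}(f)=\sum_c\hat h_f(c)$, summed over the critical points with multiplicity. It vanishes exactly when $f$ is postcritically finite (PCF).

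### Previous results

Benedetto, Ingram, Jones and Levy [BIJL] proved that the PCF points outside $\mathsf L_d$ have bounded height. Ingram [In] proved more generally that, for an ample height $h$,
$$h(\alpha)\le C\,(h_{\rm crit}(\alpha)+1)\qquad(\alpha\in\mathsf M_d(\overline{\mathbb Q})\setminus \mathsf L_d).\tag{1.1}$$
(The finitely many rigid Lattès classes are absorbed in $C$.) This gives finiteness in bounded degree over $\mathbb Q$. Over the infinite extensions considered here, the known results concern polynomials.

* Noytaptim and Petsche [NP] classified the PCF maps $z^d+c$ with $c$ totally real. Sano [Sa] classified those with $c$ in a CM field.
* Ingram and Mello [IM] proved finiteness for PCF polynomials of degree $d$ over the cyclotomic closure $K^{\rm cyc}$ of a number field $K$.
* G.-R. Zhang [Zh] proved finiteness, and a gap for $h_{\rm crit}$, for polynomials of degree $d$ over $K^{\rm ab}$.

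Zhang conjectured three statements for rational maps outside $\mathsf L_d$ [Zh, §1.6]: finiteness of the PCF points over $K^{\rm cyc}$, finiteness over $K^{\rm ab}$, and finiteness together with a height gap over $K^{\rm ab}$.

### New results

**Theorem 1.1.** *Let $d\ge2$ and $D\ge1$. Let $F$ be either $K^{\rm ab}$, for a number field $K$, or the field $\mathbb Q^{\rm tr}$ of totally real numbers. There is $\varepsilon>0$ such that*
$$\{\alpha\in \mathsf M_d(\overline{\mathbb Q})\setminus\mathsf L_d:\ [F(\alpha):F]\le D,\ \ h_{\rm crit}(\alpha)<\varepsilon\}$$
*is finite and consists of PCF classes.*

The case $F=K^{\rm ab}$, $D=1$ gives all three conjectures. The case $F=\mathbb Q^{\rm tr}$, $D=2$ gives the following, which to my knowledge is new even for cubic polynomials.

**Corollary 1.2.** *Only finitely many PCF classes in $\mathsf M_d\setminus\mathsf L_d$ have field of moduli contained in a totally real or CM field.*

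The proof does not give an effective $\varepsilon$.

### Method

The key idea of [Sa] is that complex conjugation is central on CM fields. A relation between a parameter and its complex conjugate therefore holds in every embedding at once, and can be played against the dynamics. We use this at the infinite place in §8.

For $K^{\rm ab}$ we use a central Frobenius or inertia element instead, as in Amoroso–Dvornicich [AD] and Amoroso–Zannier [AZ]. This produces an algebraic correspondence, as in the method of Ji, Song and Xie used in [Zh].

Zhang rules out such correspondences by the theory of intertwined polynomials. We use two different ingredients. The first is a height comparison (Proposition 3.1), which shows that the correspondence preserves PCF parameters. The second is a rigidity theorem (Proposition 6.2): a correspondence that preserves PCF parameters and is the identity modulo a large prime is the identity.

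## 2. Systems of marked points

We write $\|\cdot\|$ for the maximum norm, $h$ for the absolute projective height, and $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The letter $C$ denotes positive constants independent of the indices $j,k,m$. A term $O_j(1)$ may depend on $j$.

A *system* over a number field $K$ consists of the following data.

* A geometrically integral affine variety $X$ of dimension $n\ge1$, with affine coordinates $t=(t_1,t_2,\dots)$.
* Finitely many pairs $(f_i,c_i)_{i\in J}$. Here $f_i$ is given by a pair $\tilde f_i$ of binary forms of degree $d$ over $K[X]$ with invertible resultant. The point $c_i:X\to\mathbb P^1$ is given by a pair $Z_{i,0}\in K[X]^2$ with no common zero.

Put $z_{i,j}=f_i^j(c_i)$ and $Z_{i,j}=\tilde f_i^{\,j}(Z_{i,0})$. For $x\in X(\overline{\mathbb Q})$ put $\hat h_i(x)=\hat h_{f_{i,x}}(c_i(x))$ and $h(x)=h(1:t(x))$.

Let $S$ be a finite set of places containing the infinite ones. Put $\mathcal A=\mathcal O_{K,S}[t]\subset K[X]$ and $\mathcal X=\operatorname{Spec}\mathcal A$. We take $S$ so large that the data are defined over $\mathcal A$, the resultants are units, and the $Z_{i,0}$ are unimodular. For a point $y$ of $\mathcal X$ with values in a valued field, put
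$$\ell(y)=\log\|(1,t(y))\|,\qquad g_{i,j}(y)=d^{-j}\log\|Z_{i,j}(y)\|.$$
Call $y$ *good* if the field is non-archimedean and $\mathcal O_{K,S}$ maps into its valuation ring. The field may have positive characteristic, and $y$ need not be integral.

The usual resultant estimate bounds $\big|\log\|\tilde f_i(Z)\|-d\log\|Z\|\big|$ by $C\ell+C_v$. Telescoping shows that $g_i=\lim_j g_{i,j}$ exists and
$$|g_{i,j}|\le C\ell+C_v,\qquad |g_{i,j}-g_i|\le d^{-j}(C\ell+C_v)\tag{2.1}$$
on $X(\mathbb C_v)$. The same holds with $C_v=0$ at all good points. In particular $g_i$ is continuous on $X(\mathbb C_v)$, its weighted sum over all places is $\hat h_i$, and
$$|h(Z_{i,j}(x))-d^j\hat h_i(x)|\le C(h(x)+1).\tag{2.2}$$
For $I\subset J$ put $Z_{I,j}=\bigotimes_{i\in I}Z_{i,j}$, and let $g_{I,j}$, $g_I$, $\hat h_I$ denote the sums over $I$.

A sequence $x_k\in X(\overline{\mathbb Q})$ is *generic* if each proper closed subset contains only finitely many terms. It is *small* if it is generic, $h(x_k)$ is bounded, and $\hat h_J(x_k)\to0$. For a small sequence, (2.2) gives
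$$\limsup_k h(Z_{I,j}(x_k))\le C\quad\text{for all }j.\tag{2.3}$$

The tuples $(1,t)$ and $Z_{I,j}$ define base point free divisors $E$ and $B_{I,j}=\sum_{i\in I}B_{i,j}$ on a sufficiently high normal projective model of $K(X)$. The coefficient at a prime divisor is minus the least order of the entries. We regard sections as rational functions. By (2.1) we have $\pm B_{I,j}\le Cd^jE$, so
$$\dim H^0(mB_{I,j})\le C(md^j)^n\qquad(m\ge1).\tag{2.4}$$

The section ring of $B_{I,j}$ is finite over the graded algebra generated by $Z_{I,j}$. Hence there are $m_0$ and a finite tuple $\gamma$ in $H^0(m_0B_{I,j})$, both depending on $j$, with the following property. For $m\ge m_0$, the space $H^0(mB_{I,j})$ has a basis of elements $\gamma_aZ_{I,j}^\alpha$ with $|\alpha|=m-m_0$. We call it a *monomial basis*. We include in $\gamma$ all monomials of degree $m_0$ in $Z_{I,j}$. Along a small sequence, $h(\gamma(x_k))=O_j(1)$.

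Call $I$ *big* if $\limsup_j d^{-jn}(B_{I,j})^n>0$. Bigness is preserved under pullback by dominant generically finite morphisms. The next lemma is a concrete form of the bigness used in [YZ].

**Lemma 2.1.** *Let $X$ be smooth and $I$ big. After enlarging $S$, there are $0\ne b\in\mathcal A$ and an integer $\kappa\ge1$ such that*
$$\log|b|+\ell\le\kappa\, g_{I,j}\quad\text{at all good points, for all large }j.\tag{2.5}$$
*On every sufficiently small principal open subset of $X$, this holds with $b$ a unit.*

*Proof.* For infinitely many $j$ we have $B_{I,j}^n\ge d^{jn}/C$, while $B_{I,j}^{n-1}E\le Cd^{j(n-1)}$. Siu's criterion [La, Theorem 2.2.15] says that a difference $A-A'$ of nef divisors is big if $A^n>nA^{n-1}A'$. So $qB_{I,j}-d^jE$ is big for these $j$, with $q$ a fixed integer.

Fix such a $j$, and take $0\ne b\in H^0(m(qB_{I,j}-d^jE))$ for some $m\ge 1$. The functions $bt^\alpha$ with $|\alpha|\le md^j$ lie in $H^0(mqB_{I,j})$. They therefore satisfy homogeneous equations of integral dependence over the algebra generated by $Z_{I,j}$. Enlarge $S$ so that $b\in\mathcal A$ and these equations have $S$-integral coefficients. At good points, for $j'\ge j$, we get
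$$\log|b|+md^j\ell\le mqd^jg_{I,j}\le mqd^jg_{I,j'}+Cmq\,\ell .$$
If $j$ was chosen with $d^j\ge Cq+1$, this gives (2.5).

Now pass to an open set $\{a\ne0\}$ on which $b$ is invertible, with any affine coordinates, and enlarge $S$. Its function $\ell'$ satisfies $\ell'+N\log|a|\le N'\ell$ for suitable positive integers $N,N'$. Replace $b$ by $a^Nb^{N'}$. ∎

**Lemma 2.2.** *Suppose (2.5) holds with $b\in\mathcal A^\times$. Then no geometric fibre of $\mathcal X$, generic or special, contains a curve along which all $c_i$, $i\in I$, are persistently preperiodic.*

*Proof.* Sum (2.5) over the places of the function field of such a curve. This gives $1\le\kappa d^{-j}\sum_{i\in I}\deg z_{i,j}$, and the degrees are bounded. ∎

## 3. Comparison of heights

**Proposition 3.1.** *Suppose a system has a small sequence and $I$ is big. Then $\hat h_J\le C\hat h_I$ at all algebraic points of a dense open subset of $X$.*

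The use of jets in the proof is in the spirit of Ballaÿ [Ba].

*Proof.* Shrink $X$ so that it is smooth and (2.5) holds with $b$ a unit. Fix an index $0\in J$. By (2.1), after replacing $b$ by a power and increasing $\kappa$, we have
$$\log|b|+\ell+g_{0,j}\le\kappa g_{I,j}\tag{3.1}$$
at good points for large $j$. We prove $\hat h_0(x)\le\kappa\hat h_I(x)$ for each $x\in X(\overline{\mathbb Q})$. Enlarge $K$ so that $x\in X(K)$. Number the coordinates so that $u_a=t_a-t_a(x)$, $1\le a\le n$, are local parameters at $x$.

*Step 1: an auxiliary function.* Fix $0<\delta<1$ and a large $j$. Let $m$ be large in terms of $j$, and put
$$\nu=md^j,\qquad H=H^0\big(m(\kappa B_{I,j}-B_{0,j})\big).$$
By (3.1), $H$ contains $b^\nu u^\alpha$ for $|\alpha|\le\nu$. So the subspace $H'=\{P\in H:\operatorname{ord}_xP>\delta\nu\}$ has codimension at least $(\delta\nu)^n/n!$.

Let $e_1,\dots,e_N$ be a monomial basis of $H^0(m\kappa B_{I,j})$. By (2.4), $N\le C\nu^n$. Write $Z_{0,j}=(A_0,A_1)$. For $P\in H$, let $\mathbf a(P)\in K^{2N}$ list the coefficients of $PA_0^m$ and $PA_1^m$ in this basis. This identifies $H$ with the space of $(a,a')\in K^{2N}$ such that
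$$A_1^m\sum_l a_le_l=A_0^m\sum_l a_l'e_l .$$

Since $(x_k)$ is generic, this subspace is cut out over $\overline{\mathbb Q}$ by evaluating the identity at no more than $2N$ points $x_k$, with $k$ as large as we like. By (2.3), each resulting linear form has height at most $Cm+O_j(1)$. So the subspace has height at most $CNm$.

By the Bombieri–Vaaler form of Siegel's lemma [BV], a subspace of $K^{2N}$ has a basis whose heights sum to at most the height of the subspace plus $O_K(N)$. At least $(\delta\nu)^n/n!$ members of such a basis lie outside $H'$, and all heights are nonnegative. Hence there is $0\neq P\in H$ with
$$\operatorname{ord}_xP\le\delta\nu,\qquad h(\mathbf a(P))\le C\delta^{-n}m .$$

*Step 2: the product formula.* Fix $\eta>0$. Choose $0<r_v\le1$ and $\eta_v\ge0$, with $\sum n_v\eta_v\le\eta$, such that:

* $u$ identifies a neighbourhood $U_v\subset X(\mathbb C_v)$ of $x$ with the open polydisc of radius $r_v$;
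* on $U_v$, the functions $\ell$ and $\kappa g_I-g_0$ exceed their values at $x$ by at most $\eta_v$.

For almost all $v$, the point $x$ is integral with smooth reduction. There we take its residue polydisc, with $r_v=1$ and $\eta_v=0$. These choices do not depend on $\delta,j,m$.

On $U_v$ we have
$$|P|\,\|Z_{0,j}\|^m\le N^{\epsilon_v}\,\|\mathbf a(P)\|_v\,\|\gamma\|\,\|Z_{I,j}\|^{m\kappa-m_0},$$
where $\epsilon_v$ is $1$ at infinite places and $0$ otherwise. Let $\tau\in K^\times$ be a Taylor coefficient of $P$ at $x$ of order at most $\delta\nu$. Cauchy's inequality gives $|\tau|_v\le r_v^{-\delta\nu}\sup_{U_v}|P|$.

Apply the product formula to $\tau$, use (2.1), divide by $\nu$, and let $m\to\infty$. We obtain
$$0\le\kappa\hat h_I(x)-\hat h_0(x)+\eta+\delta\sum_vn_v\log(1/r_v)+(C\delta^{-n}+C')d^{-j},$$
where $C'$ is independent of $j$ and $\delta$. Now let $j\to\infty$, then $\delta\to0$, then $\eta\to0$. ∎

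## 4. Congruences along small sequences

The next proposition is the consequence of non-archimedean equidistribution that we need. We prove it directly.

**Proposition 4.1.** *Suppose a system has a small sequence $(x_k)$ and satisfies (2.5) with $I=J$ and $b\in\mathcal A^\times$. Let $v\notin S$ and $u\in\mathcal A$. Suppose there are $0<\theta<1$ and $r\ge0$ such that*
$$|u(y)|_v\le\theta\exp(r\ell(y))$$
*for every $K$-conjugate $y\in X(\mathbb C_v)$ of every $x_k$. Then $u$ vanishes at every point of the special fibre $\mathcal X_v$.*

*Proof.* Suppose $u$ is nonzero on some component of $\mathcal X_v$. This component has dimension $n$, and we may assume $t_1,\dots,t_n$ are algebraically independent on it. Let $|\cdot|_\omega$ be an absolute value of $K(X)$ extending $|\cdot|_v$ and centred at its generic point. Increase $r$ to an integer such that $u$ is a polynomial of degree at most $r$ in $t$.

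Fix a large $j$. Put $Z=Z_{J,j}$, $\nu=md^j$ and $m'=(r+1)\kappa m$. Consider the $N'\ge\nu^n/n!$ functions
$$P_\alpha=(b^{r+1}u)^\nu\, t_1^{\alpha_1}\cdots t_n^{\alpha_n},\qquad|\alpha|\le\nu .$$
By (2.5) they lie in $H^0(m'B_{J,j})$, and at all conjugates $y$ of the $x_k$ they satisfy
$$|P_\alpha(y)|_v\le\theta^\nu\|Z(y)\|_v^{m'}.\tag{4.1}$$
Their reductions at $\omega$ are linearly independent, so $|\sum\lambda_\alpha P_\alpha|_\omega=\max|\lambda_\alpha|_v$ for $\lambda_\alpha\in K$.

Let $e_1,\dots,e_N$ be a monomial basis of $H^0(m'B_{J,j})$, with $\gamma$ chosen so that $\|\gamma\|_\omega\le1$. Then $|e_l|_\omega\le1$, and $N\le CN'$ by (2.4).

The matrix expressing the $P_\alpha$ in this basis has an $N'\times N'$ minor $M$ with $|M|_v\ge1$. Otherwise, by the elementary divisor theorem, some $\sum\lambda_\alpha P_\alpha$ with $\max|\lambda_\alpha|_v=1$ would have all its coefficients of absolute value less than $1$. Its $\omega$-norm would then be less than $1$.

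Choose $y_1,\dots,y_N$ far out in the sequence with $\Delta=\det(e_l(y_a))\ne0$. At each place $w$ of a number field containing them,
$$|\Delta|_w\le (N!)^{\epsilon_w}\prod_a\|\gamma(y_a)\|_w\,\|Z(y_a)\|_w^{m'-m_0}.$$
Replacing the $N'$ basis elements that index $M$ by the $P_\alpha$ multiplies $\Delta$ by $\pm M$. So for $w\mid v$, (4.1) improves this bound by a factor $\theta^{\nu N'}$. The product formula and (2.3) give
$$n_v\,\nu N'\log(1/\theta)\le N\big(Cm+O_j(1)+\log N\big).$$
Dividing by $Nm$ and letting $m\to\infty$ gives $d^j\le C$. This is false for large $j$. ∎

## 5. The system attached to a counterexample

For Theorem 1.1 it suffices to show that the set is finite for some $\varepsilon$, since we can then decrease $\varepsilon$. Suppose it is not. Then there are distinct $\alpha_k\notin\mathsf L_d$ with $h_{\rm crit}(\alpha_k)\to0$, and we may assume $[F(\alpha_k):F]=D$ for all $k$.

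The $F$-conjugates of $\alpha_k$ form an $F$-point $a_k$ of the affine $\mathbb Q$-variety $\operatorname{Sym}^D\mathsf M_d$. After passing to a subsequence, $(a_k)$ is generic in an irreducible subvariety $V$ over $\overline{\mathbb Q}$ of dimension $n\ge1$.

Choose a finite Galois extension of $\overline{\mathbb Q}(V)$, with group $G$, over which the following are defined:

* rational maps $\varphi_1,\dots,\varphi_D$ representing the generic point of $V$;
* their critical points, and the first and second preimages of these;
* three distinct periodic points of each $\varphi_a$ with nonzero multipliers.

After shrinking $V$, we obtain a finite étale $G$-cover $\rho:X\to V$ of smooth affine varieties. It carries the system $(f_i,c_i)_{i\in J}$ that lists each $\varphi_a$ with each of its $2d-2$ critical points. We may assume that no specialization is a flexible Lattès map. We may also assume that the three periodic points stay distinct, with nonzero multipliers, on all of $X$. Let $K$ be a number field of definition, containing the given one in the abelian case.

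The height $\hat h_J(x)=\sum_ah_{\rm crit}(\varphi_{a,x})$ depends only on $\rho(x)$. Call $x$ *PCF* if it vanishes. Choose $x_k\in\rho^{-1}(a_k)$. By (1.1) the heights $h(x_k)$ are bounded, so $(x_k)$ is small.

**Lemma 5.1.** *The set $J$ is big. If $\varphi_a$ is not isotrivial, there is a big set $I$ with $|I|=n$ containing a critical point of $\varphi_a$.*

*Proof.* Let $J_a$ index the critical points of $\varphi_a$. Let $A_a$ be the pullback of a hyperplane under $X\to\mathsf M_d\subset\mathbb P^N$, $x\mapsto[\varphi_{a,x}]$. Apply (1.1) and (2.2) to points of growing height on a curve $\Gamma$ that meets $X$. This gives
$$A_a\cdot\Gamma\le Cd^{-j}(B_{J_a,j}+E)\cdot\Gamma ,\tag{5.1}$$
with $C$ independent of $\Gamma$. It also holds when $\Gamma$ is a product of $n-1$ base point free divisors, since such a product is represented by curves meeting $X$.

The divisor $\sum A_a$ is big, because $X\to\mathsf M_d^D$ is quasi-finite. So $E\cdot\Gamma\le C\sum A_a\cdot\Gamma$ for these products. Summing (5.1) over $a$ gives $d^jE\cdot\Gamma\le C\,B_{J,j}\cdot\Gamma$ for large $j$. Applying this $n$ times shows that $J$ is big.

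If $\varphi_a$ is not isotrivial, then $A_a\cdot E^{n-1}>0$. By (5.1), $B_{J_a,j}\cdot E^{n-1}\ge d^j/C$ for large $j$. Hence $B_{J_a,j}\cdot B_{J,j}^{n-1}\ge d^{jn}/C$. Expand this product. Each $B_{i,j}$ is pulled back from $\mathbb P^1$, so only terms with $n$ distinct indices survive. One of these index sets is big. ∎

Shrink $V$ once more, using Lemma 2.1 and Proposition 3.1. Then for every big $I$:

**(A)** Inequality (2.5) holds with $b$ a unit, so Lemma 2.2 applies.

**(B)** If $x\in X(\overline{\mathbb Q})$ and $c_i(x)$ is preperiodic for all $i\in I$, then $x$ is PCF.

We include among the coordinates $t$ a set of generators $\rho_1,\rho_2,\dots$ of $K[V]$.

## 6. Rigidity modulo a large prime

We begin with a lemma in the spirit of [BIJL].

**Lemma 6.1.** *Let $p>d$, and let $f\in\mathbb C_p(z)$ be PCF of degree $d$ with good reduction. If $c$ is a critical point and $f^j(c)$ has the same reduction as $c$, then $f^j(c)=c$.*

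*Proof.* We may assume $j\ge1$. The map $g=f^j$ preserves the residue disc $U$ of $c$, and $g'(c)=0$. By Hensel's lemma it has a fixed point in $U$. Choose coordinates so that $U$ is the open unit disc and the fixed point is $0$. Then $|g(z)|<|z|$ on $U\setminus\{0\}$.

Suppose $g$ has another zero in $U$, and let $r$ be the least absolute value of such a zero. The degree $e$ of $g$ on $\{|z|\le r\}$ is a product of integers at most $d$, so $p\nmid e$. By the Newton polygon, $g'$ has $e-1$ zeros in this disc. Since $g$ has at least two distinct zeros there, at most $e-2$ of the zeros of $g'$, counted with multiplicity, are zeros of $g$.

So some critical point $a$ satisfies $0<|g(a)|<r$. Its orbit has strictly decreasing nonzero absolute values, which contradicts the PCF hypothesis.

Thus $0$ is the only zero of $g$ in $U$, and every other point of $U$ has infinite orbit. Hence $c=0$. ∎

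### The choice of $S$

Put $\mathcal V=\operatorname{Spec}\mathcal O_{K,S}[\rho_1,\rho_2,\dots]$. Enlarge $S$ so that:

* $\mathcal X$ and $\mathcal V$ are smooth over $\mathcal O_{K,S}$ with geometrically integral fibres;
* $\mathcal X\to\mathcal V$ is a finite étale $G$-cover, and all the marked points extend to $\mathcal X$;
* all residue characteristics outside $S$ exceed $3d^2$.

For each non-isotrivial $\varphi_a$, fix a critical point $c$ and a set $I$ as in Lemma 5.1. Then *$c$ is not persistently preperiodic on any fibre $\mathcal X_v$.* Indeed, at a closed point of $\mathcal X_v$ the other $n-1$ points indexed by $I$ satisfy preperiodicity relations. These $n-1$ relations hold along some curve, and Lemma 2.2 applies.

Choose $\beta_1,\beta_2$ with $\varphi_a(\beta_1)=c$ and $\varphi_a(\beta_2)=\beta_1$. Since $c$ is not periodic, the points $c,\beta_1,\beta_2$ are distinct at the generic point of every fibre. Let $\psi_a$ be the conjugate of $\varphi_a$ obtained by moving them to $0,1,\infty$.

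The ratios of the coefficients of the maps $\psi_a$ generate a subfield of $K(X)$ of transcendence degree $n$. So $n$ of these ratios have linearly independent differentials. Enlarge $S$ so that this remains true on every $\mathcal X_v$.

### The rigidity theorem

Fix $v\notin S$, with residue field $\mathbb F$ of characteristic $p$. Let $\Omega\supset\overline{\mathbb Q}$ be an algebraically closed valued field extending $(K,v)$. Call $x\in X(\Omega)$ *$v$-generic* if it is integral and its reduction lies over the generic point of $\mathcal X_v$. Such a point is a generic point of $X$ over $\overline{\mathbb Q}$.

For $v$-generic points $x,x'$, let $R\subset X\times X$ be the Zariski closure of $(x,x')$ over $\overline{\mathbb Q}$, with projections $\pi_1,\pi_2$. Write $x\to x'$ if $\dim R=n$ and
$$\pi_1(w)\text{ PCF}\ \Longrightarrow\ \pi_2(w)\text{ PCF}\tag{6.1}$$
for all algebraic $w$ in a dense open subset of $R$. This relation is transitive, as one sees by taking the closure of a triple. Also $x\to gx$ for $g\in G$.

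**Proposition 6.2.** *If $x\to x'$ and $x,x'$ have the same reduction, then $x=x'$.*

*Proof.* Suppose $x\neq x'$. Extend $K$ so that $R$ and the open set in (6.1) are defined over it. The properties of $S$ persist. We work over the local ring $\mathcal O$ of $K$ at $v$.

Normalize the closure of $R$ in $\mathcal X\times\mathcal X$. The valuation of $\Omega$ is centred at a point with residue field of transcendence degree $n$ over $\mathbb F$, hence at a generic point of the special fibre. Choose an affine neighbourhood $\mathcal R$ of this point such that:

* its reduced special fibre $\mathcal Z$ is irreducible, with ideal generated by one element $\varpi$;
* $\pi_1$ and $\pi_2$ agree on $\mathcal Z$ and are quasi-finite there;
* on the generic fibre, $\pi_1$ is étale and (6.1) holds.

*Step 1: a vector field.* Let $e=\min_i\operatorname{ord}_{\mathcal Z}(\pi_2^*t_i-\pi_1^*t_i)$. Then $1\le e<\infty$. The formula
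$$\xi(\bar a)=\frac{\pi_2^*a-\pi_1^*a}{\varpi^e}\bmod\varpi$$
defines a nonzero $\mathbb F$-derivation $\xi:\mathbb F(\mathcal X_v)\to\mathbb F(\mathcal Z)$. Choose an $\mathbb F(\mathcal X_v)$-linear map $\lambda:\mathbb F(\mathcal Z)\to\mathbb F(\mathcal X_v)$ such that the derivation $\partial=\lambda\circ\xi$ is nonzero.

Fix a non-isotrivial $\varphi=\varphi_a$, with its $c$, $I$ and $\psi=\psi_a$. We shall show that $\partial$ kills the ratios of the coefficients of $\psi$ modulo $v$. As $a$ is arbitrary, the choice of $S$ then forces $\partial=0$, a contradiction.

For $j\ge1$ let $\Delta_j\in\mathcal A$ be the determinant of the lifts of $\varphi^j(c)$ and $c$. Its reduction $\bar\Delta_j$ is nonzero.

*Step 2: $\pi_2^*\Delta_j$ vanishes on each component $Y$ of $\{\pi_1^*\Delta_j=0\}\subset\mathcal R$ that meets $\mathcal Z$.*

The scheme $Y$ is flat over $\mathcal O$, of relative dimension $n-1$. Let $\bar w$ be a closed point of its special fibre. Its residue field is finite. So the $n-1$ points indexed by $I$ other than $c$ satisfy preperiodicity relations at $\pi_1(\bar w)$.

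Impose these $n-1$ equations on $Y$. The resulting scheme has dimension at least $1$ at $\bar w$, and its special fibre is finite by Lemma 2.2. Hence it contains an algebraic point $w$ of the generic fibre that specializes to $\bar w$.

By (B), $\pi_1(w)$ is PCF, and so $\pi_2(w)$ is PCF. The two points have the same reduction, so $\Delta_j(\pi_2w)$ reduces to zero. By Lemma 6.1, $\Delta_j(\pi_2w)=0$.

The closure of these points $w$ is flat over $\mathcal O$ and contains the special fibre of $Y$. It therefore equals $Y$, which proves the claim.

*Step 3: tangency or high multiplicity.* Call a prime divisor $P$ of $\mathcal X_v$ *invariant* if $\partial$ preserves the local ring $\mathcal O_P$ of $\mathcal X_v$ at $P$ and its maximal ideal. We claim that, outside a finite set of $P$ independent of $j$,
$$\operatorname{ord}_P\bar\Delta_j>0\ \Longrightarrow\ P\text{ is invariant, or }\operatorname{ord}_P\bar\Delta_j\ge p.\tag{6.2}$$

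For all but finitely many $P$, the derivation $\partial$ preserves $\mathcal O_P$, the ring $\mathbb F[\mathcal Z]\otimes\mathcal O_P$ is finite over $\mathcal O_P$, and $\lambda$ maps this ring into $\mathcal O_P$. Take such a $P$ with $\operatorname{ord}_P\bar\Delta_j>0$. Let $Q$ be the product of the distinct prime factors of $\Delta_j$ in the regular local ring $\mathcal O_{\mathcal X,P}$.

Let $P'\in\mathcal Z$ lie over $P$. Near $P'$, the function $\pi_1^*Q$ has only horizontal zeros, and they are simple because $\pi_1$ is étale on the generic fibre. By Step 2, $\pi_2^*Q$ vanishes on them. Hence
$$\frac{\pi_2^*Q-\pi_1^*Q}{\varpi^e\,\pi_1^*Q}$$
has no polar divisor through $P'$, and is regular at $P'$ by normality. Its restriction to $\mathcal Z$ is $\xi(\bar Q)/\bar Q$. This holds for every $P'$, so $\partial\bar Q/\bar Q\in\mathcal O_P$.

Write $\bar Q=s^\mu\cdot(\text{unit})$, where $s$ is a uniformizer at $P$ and $\mu\ge1$. Then $\mu\,\partial s/s\in\mathcal O_P$. So either $P$ is invariant or $p\mid\mu$. Since $\mu\le\operatorname{ord}_P\bar\Delta_j$, this proves (6.2).

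*Step 4: a Mason–Stothers argument.* Fix a normal projective compactification of $\mathcal X_v$ with an ample class. Let $\deg u$ denote the degree of the polar divisor of a function $u$.

The functions $u_j=\psi^j(0)\in\mathbb F(\mathcal X_v)$ are pairwise distinct. Over a finite field there are only finitely many functions of bounded degree, so $\deg u_j\to\infty$.

Let $\mathcal E$ be a finite set of prime divisors containing those at infinity, those excluded in Step 3, those along which two of $c,\beta_1,\beta_2$ meet, and those along which the local degree of $\psi$ at $1$ or $\infty$ jumps.

Suppose $u_j$ takes the value $0$, $1$ or $\infty$ along $P\notin\mathcal E$, with multiplicity $\mu\ge1$. Since $\psi(\infty)=1$ and $\psi(1)=0$, the function $u_j$, $u_{j+1}$ or $u_{j+2}$, respectively, vanishes along $P$ to an order between $1$ and $d^2\mu$. This order equals that of the corresponding $\bar\Delta$. By (6.2), either $P$ is invariant or $\mu\ge p/d^2$.

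Let $N_j$ be the sum of those $P$ that arise in this way and are not invariant. Then
$$\deg N_j\le\frac{3d^2}{p}\deg u_j .$$
Outside $\mathcal E$, the functions $\partial u_j/u_j$ and $\partial u_j/(u_j-1)$ have at most simple poles, all in $N_j$. Along each $P\in\mathcal E$, the pole order of a logarithmic derivative $\partial u/u$ is bounded independently of $u$. So both functions have poles bounded by $N_j+N_0$, for a fixed divisor $N_0$.

If $\partial u_j\ne0$, their quotient is $(u_j-1)/u_j$. This gives
$$\deg u_j\le\frac{3d^2}{p}\deg u_j+\deg N_0 .$$
Since $p>3d^2$, we conclude that $\partial u_j=0$ for all large $j$.

Thus $\psi$ maps infinitely many elements of the field $\ker\partial$ into that field. A map of degree $d$ is determined by linear equations from $2d+1$ of its values. So $\psi$ is defined over $\ker\partial$, as required. ∎

## 7. Proof of Theorem 1.1 for $F=K^{\rm ab}$

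The next lemma is the non-archimedean counterpart of the CM identity $\tau(\iota a)=\overline{\tau(a)}$ used in [Sa]. It is a variant of the congruences in [AD, AZ].

**Lemma 7.1.** *Let $v$ be a finite place of $K$, with uniformizer $\pi$ and residue field of order $q$. Put $\theta=|\pi|_v^{1/q}$. For each finite abelian extension $L/K$ there are $\sigma\in\operatorname{Gal}(L/K)$ and $q'\in\{1,q\}$, with $\sigma\neq1$ if $q'=1$, such that*
$$|\tau\sigma a|=|\tau a|,\qquad|\tau\sigma a-(\tau a)^{q'}|\le\theta\max(1,|\tau a|)^{q'+1}$$
*for all $a\in L$ and all $K$-embeddings $\tau:L\to\mathbb C_v$.*

*Proof.* Since every $\sigma$ is central, it suffices to treat one embedding. We choose $\sigma$ in its decomposition group, which gives the first equality. Replacing $a$ by $1/a$ if necessary, we may assume $|\tau a|\le1$.

If $v$ is unramified, take the Frobenius element and $q'=q$.

Otherwise let $e$ be the ramification index and $G_i$ the last nontrivial ramification group in the lower numbering. We use the Hasse–Arf theorem and local class field theory [Se, Chapters V and XV]. The upper jumps are integers. The group $G_i$ is a quotient of one step of the unit filtration of $K_v$, so $|G_i|\le q$.

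If $i=0$, then $e\le q$. If $i>0$, let $i'$ be the preceding nonnegative jump, or $0$ if there is none. The difference of the corresponding upper indices is $(i-i')|G_i|/e$, and it is a positive integer. In both cases $i+1\ge e/q$. So any $1\ne\sigma\in G_i$ works with $q'=1$. ∎

Fix $v\notin S$, with $S$ as in §6. Apply Lemma 7.1 to $L_k=K(\rho(x_k))$. Extend the resulting $\sigma_k$ to $\overline{\mathbb Q}$ and put $y_k=\sigma_kx_k$. After passing to a subsequence, $q'$ is constant and $(x_k,y_k)$ is generic in an irreducible subvariety $W\subset X\times X$. Both projections of $W$ are dominant. Extend $(K,v)$ so that $W$ is defined over $K$, keeping the numbers $q,q',\theta$.

The pairs from both factors make $W$ a system with a small sequence. It satisfies (2.5) with the unit $b(x)b(y)$. Its model $\mathcal W$ is the closure of $W$ in $\mathcal X\times\mathcal X$. By Lemma 7.1 and Proposition 4.1,
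$$\rho_i(y)=\rho_i(x)^{q'}\quad\text{at all points of }\mathcal W_v,\text{ for all }i.\tag{7.1}$$

*The fibre $\mathcal W_v$ is not empty.* Otherwise $1/p$ is a polynomial in the coordinates of $W$ with $v$-integral coefficients. Then $1\le|p|_v\exp\big(C\ell(x)+C\ell(y)\big)$ on $W(\mathbb C_v)$. At conjugates of $(x_k,y_k)$ we have $|\rho_i(y)|=|\rho_i(x)|$. Since $\mathcal X\to\mathcal V$ is finite, this gives $\ell(y)\le C\ell(x)$ there. So $u=1$ satisfies the hypothesis of Proposition 4.1 on $X$, which is absurd.

By (7.1), both projections are quasi-finite on $\mathcal W_v$. Hence $\dim W=n$, and every component of $\mathcal W_v$ dominates both copies of $\mathcal X_v$.

Choose an absolute value on $K(W)$ extending $v$ and centred at the generic point of such a component. Let $\Omega$ be an algebraic closure of the completion. We obtain $v$-generic points $x,y\in X(\Omega)$ whose reductions satisfy (7.1). Each copy of $J$ is big on $W$, so Proposition 3.1 gives $x\to y$ and $y\to x$.

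**Claim.** *There is a $v$-generic $x'$ with $x\to x'$ such that $\rho(x')$ and $\rho(x)$ are different but have the same reduction.*

If $q'=1$, take $x'=y$. Indeed $\sigma_k\ne1$ on $L_k$, so $\rho(y_k)\ne\rho(x_k)$, and hence $\rho(y)\neq\rho(x)$.

Suppose $q'=q$. Let $\mathcal H\subset\Omega$ be the completion of $K(\rho(y))$. Then $\Omega$ is an algebraic closure of $\mathcal H$. The residue field of $\mathcal H$ is $\mathbb F(\mathcal V_v)$, generated over $\mathbb F$ by the reductions of the $\rho_i(y)$. As $n\ge1$, one of these reductions is not a $p$-th power. By (7.1), the corresponding $\rho_i(x)$ is not in $\mathcal H$.

Choose an $\mathcal H$-automorphism $\iota$ of $\Omega$ that moves $\rho_i(x)$, and put $x'=\iota x$. Since $\iota$ is an isometry, $x'$ is $v$-generic. The reductions of $\rho(x')$ and $\rho(x)$ have the same coordinatewise $q$-th power, so they are equal. Finally, $(\iota x,\iota y)$ is a generic point of $W$, and $\iota y\in Gy$. Thus $x\to y\to\iota y\to x'$. This proves the claim.

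The group $G$ acts transitively on the geometric fibres of $\mathcal X\to\mathcal V$. So some $gx'$ has the same reduction as $x$. Proposition 6.2 gives $x=gx'$, contradicting $\rho(x)\ne\rho(x')$. ∎

## 8. Proof of Theorem 1.1 for $F=\mathbb Q^{\rm tr}$

Fix an embedding $K\subset\mathbb C$. The functions $g_i$ are continuous and plurisubharmonic on $X(\mathbb C)$. Put $T_i=dd^cg_i$ and $T=\sum_{i\in J}T_i$.

We use the equidistribution theorem of Yuan and Zhang [YZ, Theorem 6.2.3 and Lemma 5.4.4], applied to the section $(c_i)_{i\in J}$ of $X\times(\mathbb P^1)^J$; see also [Ga2]. It states:

> If $T^n\ne0$, then the Galois orbits of a small sequence converge to $T^n/\int T^n$, tested against compactly supported continuous functions on $X(\mathbb C)$.

The coordinates of $\operatorname{Sym}^D\mathsf M_d$ are real at every conjugate of every $x_k$. Hence
$$\text{these coordinates are real on }\operatorname{supp}T^n.\tag{8.1}$$

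To contradict this, we use a version of a criterion of Buff–Epstein [BE] and Gauthier [Ga1].

**Lemma 8.1.** *Let $y\in X(\mathbb C)$. For $1\le l\le n$, let $p_l(x)$ be a repelling periodic point of $f_{i_l,x}$, holomorphic for $x$ near $y$. If $y$ is an isolated solution of the $n$ equations $z_{i_l,j_l}(x)=p_l(x)$, then $y\in\operatorname{supp}T^n$.*

*Proof.* Let $N$ be a common period. Let $\lambda_l(x)$ be the multiplier of $f_{i_l,x}^N$ at $p_l(x)$, and $\Phi_l(x,\cdot)$ its Poincaré linearizing function. On a small ball around $y$, write $z_{i_l,j_l}(x)=\Phi_l(x,w_l(x))$ with $w_l(y)=0$. Then
$$z_{i_l,\,j_l+kN}(x)=\Phi_l(x,\Psi_{k,l}(x)),\qquad\Psi_{k,l}=\lambda_l^kw_l .$$
Put $\Psi_k=(\Psi_{k,l})_l$, and let $U_k$ be the preimage in the ball of the unit polydisc $\mathbb D^n$. Since $y$ is an isolated zero of $(w_l)$, the sets $U_k$ shrink to $y$. For large $k$, the map $\Psi_k:U_k\to\mathbb D^n$ is proper, of some degree $e_k\ge1$.

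Let $G_l(x,\zeta)$ be the escape rate of $\tilde f_{i_l,x}$ at a holomorphic lift of $\Phi_l(x,\zeta)$. It is continuous and plurisubharmonic. The current $dd^c\,G_l(x,\Psi_{k,l}(x))$ is a positive multiple of $T_{i_l}$. The function $G_l(y,\cdot)$ is not harmonic near $0$, since $p_l(y)$ is in the Julia set.

Let $\chi\ge0$ be a smooth cutoff function on $\mathbb D^n$, equal to $1$ near $0$. Then
$$\int_{U_k}(\chi\circ\Psi_k)\bigwedge_l dd^c\,G_l(y,\Psi_{k,l}(x))=c\,e_k,$$
with $c>0$ independent of $k$.

Replace $G_l(y,\cdot)$ by $G_l(x,\cdot)$, one factor at a time. The potentials change by $o(1)$ uniformly on $U_k$. Integrate by parts as in the Chern–Levine–Nirenberg inequality, using cutoff functions pulled back by $\Psi_k$. The integral changes by at most $o(1)\int_{U_k}\Psi_k^*\mathrm{vol}=o(e_k)$. So $T^n(U_k)>0$ for all large $k$. ∎

Take a big set $I=\{1,\dots,n\}$, as provided by Lemma 5.1. We construct irreducible subvarieties $X=Y_0\supset Y_1\supset\dots\supset Y_n$ over $\overline{\mathbb Q}$, with $\dim Y_l=n-l$. After renumbering $I$, each $Y_l$ will satisfy an equation $z_{l,j_l}=p_l$, where $p_l$ is one of the three marked periodic points of $f_l$.

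Given $Y_{l-1}$, choose a curve in it. By the proof of Lemma 2.2, for some $i\in I$ the degrees of the $z_{i,j}$ on this curve are unbounded. Necessarily $i\ge l$, and we renumber so that $i=l$. By Riemann–Hurwitz, maps from a fixed affine curve to $\mathbb P^1\setminus\{0,1,\infty\}$ have bounded degree. Taking cross-ratios, we see that some $z_{l,j_l}$ meets one of the three marked points, say $p_l$, without being identically equal to it. Let $Y_l$ be a component of $Y_{l-1}\cap\{z_{l,j_l}=p_l\}$.

Let $Y_n=\{y\}$. By (B), $y$ is PCF. Every cycle of a PCF map is superattracting or repelling, and the marked multipliers are nonzero. So all the $p_l(y)$ are repelling. By Lemma 2.2, $y$ is an isolated solution of the $n$ equations. Hence the first $n-1$ equations define a set of dimension one near $y$.

Let $\mathbb D$ be a small disc in the normalization of $Y_{n-1}$, centred over $y$, on which all the $p_l$ remain repelling. Let $\mathcal B\subset\mathbb D$ be the bifurcation locus of the family $f_n$. It contains the centre, where $c_n$ lands non-persistently on a repelling cycle.

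By Montel's theorem, the parameters at which some critical point of $f_n$ lands non-persistently on a repelling cycle are dense in $\mathcal B$. Away from the centre, the first $n-1$ equations locally cut out the image of $\mathbb D$. So each such parameter other than the centre satisfies the hypothesis of Lemma 8.1, as does $y$ itself. Therefore $\mathcal B$ maps into $\operatorname{supp}T^n$.

Some coordinate of $\operatorname{Sym}^D\mathsf M_d$ is nonconstant on $\mathbb D$, and by (8.1) it is real on $\mathcal B$. Thus $\mathcal B$ has Hausdorff dimension at most $1$. But McMullen [Mc], using Shishikura's theorem, proved that a nonempty bifurcation locus of a holomorphic family of rational maps over a disc has Hausdorff dimension $2$. This contradiction completes the proof of Theorem 1.1. ∎
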